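# Transience of weakly once-reinforced random walks on transitive graphs of stretched exponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $\delta$ once-reinforced random walk ($\delta$-ORRW) gives weight $\delta$ to the edges it has crossed and weight $1$ to all others. We prove that for $\delta$ close to $1$ it is transient, with linearly growing range, on every vertex-transitive graph whose balls of radius $r$ have volume at least $\exp(br^\gamma)$ for some $b,\gamma>0$. This covers all transitive graphs of exponential growth, amenable or not, and Grigorchuk's group. The proof applies to every weak, invariant, local self-interaction. It also gives a finite-size criterion that is valid at any strength of reinforcement.

## 1 Introduction

Let $G=(V,E)$ be a connected, locally finite graph and let $\delta>0$. The $\delta$-ORRW $X=(X_n)_{n\ge0}$ leaves its current vertex through an edge chosen with probability proportional to its weight. An edge has weight $1$ until the walk first crosses it, in either direction, and weight $\delta$ from then on. The case $\delta=1$ is simple random walk (SRW). We call $X$ *transient* if almost surely it visits each vertex finitely often.

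On a finite graph every edge is eventually crossed and $X$ turns into SRW. Huang, Liu and Xiang [13] proved a large deviation principle describing the exceptions to this picture.

On an infinite graph the reinforcement never stops acting, and the main question is whether it forces the walk to return. Beffara and Sidoravicius conjectured that on $\mathbb Z^d$, $d\ge3$, the walk is transient for $\delta$ close to $1$ and recurrent for large $\delta$ (see [1, 9]). This paper proves the transient half of that picture on transitive graphs of fast growth.

### 1.1 Overview of results

From now on $G$ is infinite and vertex-transitive, with degree $k$ and root $o$. We write $B(x,r)$ for its balls and assume that, for some $b>0$ and $\gamma\in(0,1]$,
$$|B(o,r)|\ge \exp(br^\gamma)\qquad\text{for all integers } r\ge1. \tag{1.1}$$
Let $R_n=\{X_0,\dots,X_n\}$ be the range.

**Theorem 1.1.** *Under (1.1) there are $\varepsilon,c,C>0$ such that, whenever $\max(\delta,1/\delta)\le1+\varepsilon$, the $\delta$-ORRW is transient. More precisely,*
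$$\sup_x\mathbb P(X_n=x)\le C\exp\big(-\exp(c(\log n)^{\gamma^2})\big)\qquad(n\ge1), \tag{1.2}$$
$$\liminf_{n\to\infty}|R_n|/n>0\quad\text{almost surely}. \tag{1.3}$$
*For exponential growth $(\gamma=1)$, the right side of (1.2) is $C\exp(-n^c)$.*

The new cases are the amenable graphs. For example, the theorem applies to every Cayley graph of a solvable or linear group that is not virtually nilpotent. We know of no transitive graph of superpolynomial growth to which it does not apply.

The result falls short of the conjecture on $\mathbb Z^d$. Our proof says nothing about graphs of polynomial growth, and we do not prove recurrence for large $\delta$.

### 1.2 Literature review

#### 1.2.1 Background on ORRWs

The model is due to Davis [7]. It is transient on regular trees for every $\delta>1$ [8]. It has a phase transition on certain trees of polynomial growth [15], and the critical parameter of a general tree was identified in [4]. Recurrence on ladders and cylinders is known for parts of the parameter range [19, 14]. On $\mathbb Z^d$, Bou-Rabee and Peres [2] proved that the range is at least of order $n^{d/(d+1)}$ for every $\delta\ge1$.

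The closest earlier results are two transience theorems for weak reinforcement. Collevecchio and Tarrès [5] treat non-amenable graphs, and Elboim and Kozma [9] treat $\mathbb Z^d$ with $d\ge6$.

#### 1.2.2 Related works on the method

The proof in [5] uses a change of measure to SRW and shows that return probabilities decay exponentially. On an amenable graph they do not (Example 4.4).

The proof in [9] is an induction on time, following a scheme of Elboim and Sly [10]. We borrow this scheme. We also borrow an idea of [9]: increasing the capacity of the range gives the walk chances to escape, so the range cannot become locally large. Section 3.1 is a version of that argument.

The proof in [9] also approximates the walk by Brownian motion, which is not available here. We use the mass transport principle instead, together with a splitting in the style of Doeblin and Nummelin [18] and the averaging argument of Coulhon and Saloff-Coste [6].

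### 1.3 Outline of the paper

Section 2 states the general results and three tools. Section 3 contains the proofs of the main results. Section 4 gives examples, and Section 5 proves the three tools.

## 2 Main results and preliminaries

### 2.1 Main results

A path $\pi=(x_0,\dots,x_t)$ moves along edges, and we also write $\pi$ for its set of vertices. Put $X[s,t]=(X_s,\dots,X_t)$, and let $(\mathscr F_t)$ be the filtration of $X$. Fix a closed group $H$ of automorphisms acting transitively on $G$.

**Definition 2.1.** The *local history* of $\pi$ consists of its endpoint $x_t$ and the chronological list of its steps that start or end at $x_t$. A *local rule* assigns to each local history a probability distribution on the neighbours of its endpoint, in a way that commutes with $H$. The associated walk draws each step from this distribution.

The rule is *$\kappa$-elliptic* if all its probabilities are at least $\kappa$. It is *$\varepsilon$-weak* if they all lie in $[(1-\varepsilon)/k,(1+\varepsilon)/k]$.

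The $\delta$-ORRW follows a local rule with $H=\operatorname{Aut}(G)$, and this rule is $\varepsilon$-weak when $\max(\delta,1/\delta)\le1+\varepsilon$. So Theorem 1.1 is a special case of the following.

**Theorem 2.2.** *Under (1.1) there are $\varepsilon,c,C>0$ such that (1.2) and (1.3) hold for every $\varepsilon$-weak local rule.*

Let $\mathbb P_x$ be the law of the walk started at $x$ with no history, and let $\mathbb P=\mathbb P_o$. Define
$$p_t=\sup_x\mathbb P(X_t=x),\qquad \Lambda_t=\max\{s'-s:\ 0\le s\le s'\le t,\ X_s=X_{s'}\}.$$
Thus $\Lambda_t$ is the duration of the longest loop up to time $t$. For $c\in(0,1)$ put
$$\beta=\gamma^2,\qquad \psi(t)=\exp\big(c(\log t)^\beta\big),\qquad g(t)=\exp\big((\log t)^{\beta/2}\big).$$

The group $H$ is *unimodular* if the mass transport principle holds: $\sum_yF(x,y)=\sum_yF(y,x)$ for every $H$-invariant $F\ge0$. In that case every $H$-invariant stochastic kernel is doubly stochastic. In particular,
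$$\sum_y\mathbb P_y(X_t=z)=1\qquad\text{for all } z,t. \tag{2.1}$$
If $G$ is amenable, then $H$ is unimodular [20].

**Theorem 2.3 (Finite-size criterion).** *Assume (1.1), let $H$ be unimodular, and let $\kappa\in(0,1/k]$. For every sufficiently small $c>0$ and all $K,n_1\ge1$, there is $n_0$ with the following property. Suppose that a $\kappa$-elliptic local rule satisfies*

- **(A)** $p_t\le Ke^{-\psi(t)}$ *for* $1\le t\le n_0$,
- **(B)** $\mathbb P(\Lambda_t>g(t))\le1/4$ *for* $n_1\le t\le n_0$.

*Then $p_t\le e^{-\psi(t)}$ and $\mathbb P(\Lambda_t>g(t))\le t^{-3}$ for all $t>n_0$, and (1.3) holds.*

**Corollary 2.4.** *Assume (1.1) and let $\operatorname{Aut}(G)$ be unimodular. Consider the set of $\delta>0$ for which the $\delta$-ORRW satisfies (1.2) for some $c,C$, and $\mathbb P(\Lambda_n>g(n))\to0$. This set is open and contains $1$.*

### 2.2 Three tools

Let $\pi$ be a path ending at $x$, and let $\mathbb P^\pi$ be the law of the continuation of a walk that began with $\pi$. For a path $\eta=(\eta_0,\dots,\eta_t)$ from $x$, a *contact* with $\pi$ is an index $i\in[0,t]$ with $\eta_i\in\pi$.

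**Lemma 2.5 (Comparison).** *For a $\kappa$-elliptic local rule, if $\eta$ has at most $M$ contacts with $\pi$, then*
$$\kappa^M\,\mathbb P_x(\eta)\le\mathbb P^\pi(\eta)\le\kappa^{-M}\,\mathbb P_x(\eta).$$

The next lemma is a form of Khasminskii's lemma.

**Lemma 2.6 (Last visits).** *Let $D\subseteq\{0,\dots,n\}$ be a random set with $\{t\in D\}\in\mathscr F_t$ for all $t$. For an integer delay $d\ge0$, put $q_t=\mathbb P(D\cap(t+d,n]=\emptyset\mid\mathscr F_t)$. Then for every integer $i\ge1$,*
$$\mathbb P\Big(\sum_{t\in D}q_t\ge3(d+1)i\Big)\le e^{-i}\,\mathbb P(D\neq\emptyset).$$

**Lemma 2.7 (Spreading).** *Assume (1.1), let $H$ be unimodular, and let $P$ be the kernel of SRW. There are $c_1,C_1>0$, depending only on $k,b,\gamma$, such that for every probability measure $\mu$ on $V$ and all $H$-invariant stochastic kernels $Q_1,\dots,Q_s$,*
$$\sup_y\,(\mu PQ_1PQ_2\cdots PQ_s)(y)\le C_1\exp(-c_1s^{\gamma/3}).$$

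### 2.3 The approach

We prove Theorem 2.3 by induction on time, in four steps.

1. The range has few points in each ball of a suitable radius (Proposition 3.2).
2. By (1.1), the walk is therefore always near a point from which a fresh walk would avoid the past. Ellipticity lets it go there and restart (Lemma 3.3).
3. Hence long loops are rare (Proposition 3.4).
4. Up to a controlled factor, the law of the walk is bounded by that of a process which sometimes forgets its past and takes an SRW step. Lemma 2.7 applies to this process and closes the induction (Proposition 3.5).

## 3 Transition probabilities and range

In Sections 3.1–3.4, $H$ is unimodular, the rule is $\kappa$-elliptic, and $n$ is large. We assume **(A) for $1\le t\le n$ and (B) for $n_1\le t<n$.** The word "large" and all asymptotic notation depend only on $k,b,\gamma,\kappa,c,K,n_1$.

A function of $n$ is *negligible* if it is at most $\exp((\log n)^{o(1)})$. Sums and products of negligible functions are negligible.

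Since $\psi(s)\ge4\log s$ for large $s$, assumption (A) gives, for all large $t$,
$$\sum_{t<s\le n}p_s\le Ke^{-\psi(t)/2}\sum_{s>t}s^{-2}\le e^{-\psi(t)/2}. \tag{3.1}$$

Let $u$ and $u'$ be the least integers with $\psi(u)\ge(\log n)^2$ and $\psi(u')\ge u^2$. Then
$$u\ge(\log n)^2,\qquad \log u=O\big((\log\log n)^{1/\beta}\big),\qquad \log u'=O\big((\log\log n)^{1/\beta^2}\big),$$
so $u$ and $u'$ are negligible.

Put $U_x=B(x,3u+1)$, so that $|U_x|\le k^{3u+2}$. By (3.1), for all $x,y$ and all sets $A$ with $|A|\le n+1$,
$$\mathbb P_y(X\text{ visits }A\text{ during }(u,n])\le n^{-4},\qquad \mathbb P_y(X\text{ visits }U_x\text{ during }(u',n])\le n^{-4}. \tag{3.2}$$

Finally, put $g_0=g(2u)$. Then $g_0=\exp(O(\sqrt{\log\log n}))=(\log n)^{o(1)}$, so $\kappa^{-g_0}$ is negligible.

### 3.1 The range is thin

Call a set *$v$-thin* if it has at most $v$ points in each ball of radius $2u+1$. Define
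$$\operatorname{Esc}(A,z)=\mathbb P_z(X_i\notin A\text{ for }1\le i\le u).$$

**Lemma 3.1.** *If $|A|\le n+1$, then for every $x$,*
$$|A\cap B(x,2u+1)|\le2(u+1)\kappa^{-g_0-1}\sum_{z\in A\cap U_x}\operatorname{Esc}(A,z).$$

*Proof.* Let $y\in A\cap B(x,2u+1)$. By (B) at time $2u$ and by (3.2), with $\mathbb P_y$-probability at least $1/2$ we have $\Lambda_{2u}\le g_0$ and no visit to $A$ during $(u,2u]$.

On this event let $t\le u$ be the time of the last visit to $A$ in $[0,2u]$. Then $X_t\in A\cap U_x$, and $X[t,t+u]$ avoids $A$ after its starting point. A contact of this path with $X[0,t]$ at index $i$ closes a loop of duration at least $i$. So there are at most $g_0+1$ contacts, and Lemma 2.5 gives
$$\frac12\le\sum_{t=0}^u\ \sum_{z\in A\cap U_x}\mathbb P_y(X_t=z)\,\kappa^{-g_0-1}\operatorname{Esc}(A,z).$$
Sum over $y$ and use (2.1). ∎

**Proposition 3.2.** *There is a negligible $w=w(n)\ge1$ such that, for every $J\ge1$,*
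$$\mathbb P(R_n\text{ is not }wJ\text{-thin})\le n^{-5}e^{-J}.$$

*Proof.* Fix $x$. Apply Lemma 2.6 to $D_x=\{t\le n:X_t\in U_x\}$ with delay $u'$.

Let $t\in D_x$, and consider a walk started at $X_t$ with no history. By (3.2), with probability at least $\operatorname{Esc}(R_t,X_t)-2n^{-4}$ it avoids $R_t$ during $[1,n]$ and avoids $U_x$ during $(u',n]$. Such a path has exactly one contact with $X[0,t]$. By Lemma 2.5,
$$q_t\ge\kappa\big(\operatorname{Esc}(R_t,X_t)-2n^{-4}\big).$$
Since $\operatorname{Esc}(A,z)$ is decreasing in $A$,
$$\sum_{z\in R_n\cap U_x}\operatorname{Esc}(R_n,z)\le\sum_{t\in D_x}\operatorname{Esc}(R_t,X_t)\le1+\kappa^{-1}\sum_{t\in D_x}q_t.$$
By Lemmas 2.6 and 3.1, outside an event of probability at most $e^{-i}\,\mathbb P(D_x\ne\emptyset)$,
$$|R_n\cap B(x,2u+1)|\le2(u+1)\kappa^{-g_0-1}\big(1+3\kappa^{-1}(u'+1)i\big).$$

Now $\sum_x\mathbb P(D_x\neq\emptyset)\le(n+1)k^{3u+2}$. Take
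$$i=\big\lceil J+\log\big(n^5(n+1)k^{3u+2}\big)\big\rceil,$$
which is at most $J$ times a negligible function. A union bound over $x$ finishes the proof. ∎

### 3.2 Restarting the walk

For $v\ge1$ put
$$j(v)=\Big\lceil\big(b^{-1}\log(10v(u+1))\big)^{1/\gamma}\Big\rceil.$$
By (1.1), $|B(o,j(v))|\ge10v(u+1)$. Also $j(v)\ge j(1)\to\infty$ as $n\to\infty$.

The *restart path* $Z$ of radius $j$ from $x$ is the concatenation of three pieces:

- a step from $x$ to a uniform neighbour $x'$;
- a uniformly chosen geodesic $\sigma$ from $x'$ to a uniform point $y\in B(x',j)$;
- a walk $W=(W_0,\dots,W_n)$ with law $\mathbb P_y$.

We write $\mathbf P$ for the law of this construction. For a path $\pi$ ending at $x$, define
$$\mathcal G=\{W_i\notin\sigma\text{ for }j<i\le n\},\qquad \mathcal A_\pi=\{W_i\notin\pi\text{ for }0\le i\le n\}.$$

**Lemma 3.3.** *Let $1\le v\le v'$ and $j=j(v')\le u$. Let $\pi$ end at $x$, have at most $n+1$ vertices, and be $v$-thin.*

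*(a) We have $\mathbf P(\mathcal G)\ge\frac9{10}$ and $\mathbf P(\mathcal A_\pi^c)\le\frac v{10v'}+n^{-4}$. In particular, $\mathbf P(\mathcal G\cap\mathcal A_\pi)\ge\frac34$.*

*(b) For every path $\eta$ from $x$ of length $t\le n$,*
$$\mathbb P^\pi(\eta)\ge\kappa^{2j+2}\,\mathbf P\big(Z[0,t]=\eta,\ \mathcal G\cap\mathcal A_\pi\big).$$

*Proof.* (a) By (3.1), $\mathbf P(\mathcal G^c)\le(j+1)e^{-\psi(j)/2}\le1/10$.

By (3.2), $W$ visits $\pi$ after time $u$ with probability at most $n^{-4}$. Up to time $u$ it stays in $B(x,2u+1)$, which contains at most $v$ points $z$ of $\pi$. For each such $z$ and each $i\le u$, (2.1) gives $\mathbf P(W_i=z)\le1/|B(o,j)|$. The sum over $z$ and $i$ is at most $v/(10v')$.

(b) Condition on $(x',\sigma)$, and suppose that the event on the right has positive conditional probability. Then $\eta$ begins with at most $j+1$ steps determined by $(x',\sigma)$. Under $\mathbb P^\pi$ these steps have probability at least $\kappa^{j+1}$. If $\eta$ ends there, we are done.

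Otherwise the remainder $\eta'$ starts at $y$ and meets $\pi\cup\sigma$ only at indices at most $j$. Lemma 2.5 gives $\mathbb P^\pi(\eta)\ge\kappa^{2j+2}\,\mathbb P_y(\eta')$, and $\mathbb P_y(\eta')$ bounds the conditional probability of the event. Now average over $(x',\sigma)$. ∎

### 3.3 Long loops are rare

**Proposition 3.4.** $\mathbb P(\Lambda_n>g(n))\le n^{-3}$.

*Proof.* Let $j=j(w)$. Then $j=(\log n)^{o(1)}\le u$, and $\kappa^{-2j-2}$ is negligible. For $s\le n$, apply Lemma 2.6 with delay $j$ to
$$D_s=\{t\in[s,n]:X_t\in R_s\}.$$

Suppose that $t\ge s$ and that $R_t$ is $w$-thin, and take $\pi=X[0,t]$. On $\mathcal A_\pi$ the restart path avoids $R_t\supseteq R_s$ after its first $j$ steps. So Lemma 3.3 gives $q_t\ge\kappa^{2j+2}/2$.

Define the negligible quantity $M=6(j+1)\lceil6\log n\rceil\kappa^{-2j-2}$. By Proposition 3.2 and Lemma 2.6,
$$\mathbb P\big(\max_s|D_s|>M\big)\le n^{-5}+(n+1)n^{-6}.$$

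If $|D_s|\le M$, then $X[s,t]$ has at most $M$ contacts with $X[0,s]$. By Lemma 2.5,
$$\mathbb P(X_t=X_s,\ |D_s|\le M)\le\kappa^{-M}p_{t-s}.$$
By (3.1), the sum of these bounds over all $s<t\le n$ with $t-s>g(n)$ is at most
$$(n+1)\kappa^{-M}\exp\big(-\psi(\lfloor g(n)\rfloor)/2\big).$$
We have $\log\psi(\lfloor g(n)\rfloor)\ge\frac c2(\log n)^{\beta^2/2}$, while $\log M=(\log n)^{o(1)}$. So this last bound is at most $n^{-5}$, and the proposition follows. ∎

### 3.4 The upper bound for the transition probabilities

Put $a=2c+2\log(1/\kappa)\,(2c/b)^{1/\gamma}$. We take $c$ so small that
$$\frac{4a}\gamma\le\frac18,\qquad 2\log(1/\kappa)\Big(\frac{5a}{b\gamma}\Big)^{1/\gamma}\le\frac18. \tag{3.3}$$
This is the only restriction on $c$ in Theorem 2.3.

**Proposition 3.5.** $p_{n+1}\le e^{-\psi(n+1)}$.

*Proof.* Write $\ell=\log n$, and set
$$J=2\psi(n),\qquad v=wJ,\qquad m=\lfloor\sqrt n\rfloor.$$
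Since $w$ and $u$ are negligible,
$$\log(10v(u+1))\le2c\,\ell^\beta. \tag{3.4}$$

**Step 1: the walk seldom meets its distant past.** Let
$$D=\{t\in[m-1,n]:X_t\in R_{t-m+1}\},\qquad j_0=j(v).$$
By (3.4), $j_0\le(2c/b)^{1/\gamma}\ell^\gamma+1\le u$. Apply Lemma 2.6 to $D$ with delay $j_0$.

Suppose that $R_t$ is $v$-thin, take $\pi=X[0,t]$, and consider the restart path of radius $j_0$. By Lemma 3.3 and Proposition 3.4, with probability at least $1/2$ the event $\mathcal G\cap\mathcal A_\pi$ occurs and $W$ has no loop longer than $g(n)$.

On this event, a point $Z_i$ with $i>j_0$ does not belong to $R_t$. Any loop of $Z$ ending at index $i$ has duration at most $\max(g(n),2j_0+1)<m-1$. So a walk that follows $Z$ from time $t$ produces no element of $D$ after $t+j_0$. Hence $q_t\ge\kappa^{2j_0+2}/2$.

Define
$$M_1=6(j_0+1)\lceil J\rceil\kappa^{-2j_0-2},\qquad \mathcal K=\{R_n\text{ is }v\text{-thin and }|D|\le M_1\}.$$
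By Proposition 3.2, Lemma 2.6 and the definition of $a$,
$$\mathbb P(\mathcal K^c)\le2e^{-J},\qquad J\le M_1\le\exp(a\ell^\gamma). \tag{3.5}$$

**Step 2: truncating the memory.** Cut $X[0,n+1]$ into consecutive blocks $\omega_0,\dots,\omega_N$, each starting where the previous one ends. The block $\omega_0$ has length in $[m,2m)$ and all the others have length $m$. Thus $N\ge\sqrt n/2$.

Let $\omega^-$ be the block $\omega$ with its first vertex deleted. For a path $\eta$ of length $m$ from the endpoint of $\omega$, set
$$T(\omega,\eta)=\mathbb P^{\omega^-}(\eta).$$

Consider a step taken at time $t$ in a block $\omega_i$ with $i\ge1$. Every earlier step that $T$ ignores has both endpoints in $R_{t-m+1}$. If $t\notin D$, then $T$ uses the true local history at this step. Hence every path in $\mathcal K$ satisfies
$$\mathbb P(\omega_0\omega_1\cdots\omega_N)\le\kappa^{-M_1}\,\mathbb P(\omega_0)\prod_{i=1}^NT(\omega_{i-1},\omega_i). \tag{3.6}$$

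**Step 3: splitting the kernel.** Set
$$L=\exp(4a\gamma^{-1}\ell^\gamma),\qquad j=j(Lv),\qquad \lambda=L/N.$$
By (3.4) and $2c\le a$, we have $j\le(5a/(b\gamma))^{1/\gamma}\ell+1\le u$. By (3.3), $L\le n^{1/8}$ and $\kappa^{2j+2}\ge\kappa^4n^{-1/8}$. Consequently,
$$\lambda\le2n^{-3/8}\le\kappa^{2j+2}/2.$$

Let $\omega$ end at $x$. For the restart path of radius $j$ from $x$, define
$$\nu_x(\eta)=\mathbf P(Z[0,m]=\eta\mid\mathcal G),\qquad \nu^\omega(\eta)=\mathbf P(Z[0,m]=\eta,\ \mathcal A_{\omega^-}\mid\mathcal G).$$
Then $\nu^\omega\le\nu_x$. Let $1-\theta_\omega$ be the total mass of $\nu^\omega$.

If $\omega^-$ is $v$-thin, Lemma 3.3 gives $\theta_\omega\le1/L$ and $T(\omega,\cdot)\ge\lambda\nu^\omega$. In that case define the probability measure
$$S(\omega,\cdot)=\frac{T(\omega,\cdot)-\lambda\nu^\omega}{1-\lambda+\lambda\theta_\omega}.$$
Otherwise put $S(\omega,\cdot)=T(\omega,\cdot)$. In both cases $S(\omega,\cdot)$ depends only on $\omega^-$, and $S$ commutes with $H$. Let
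$$T'(\omega,\cdot)=\lambda\nu_x+(1-\lambda)S(\omega,\cdot).$$

When $\omega^-$ is $v$-thin,
$$T(\omega,\cdot)\le\lambda\nu_x+(1-\lambda+\lambda/L)S(\omega,\cdot)\le(1+2\lambda/L)\,T'(\omega,\cdot).$$
Let $Y$ be the process whose first block has law $\mathbb P$ and whose later blocks are drawn from $T'$. On $\mathcal K$ the blocks $\omega_0,\dots,\omega_{N-1}$ are $v$-thin, and $(1+2\lambda/L)^N\le e^2$. So (3.6) yields
$$\mathbb P(X_{n+1}=y,\ \mathcal K)\le e^2\kappa^{-M_1}\,\mathbb P(Y_{n+1}=y). \tag{3.7}$$

**Step 4: the process $Y$ spreads out.** Construct $Y$ by marking each of the blocks $1,\dots,N$ independently with probability $\lambda$. Marked blocks are drawn from $\nu$, and unmarked blocks from $S$. Condition on the marks, and let $s$ be their number.

The event $\mathcal G$ involves only $\sigma$ and $W$. By transitivity, its probability given $x'$ does not depend on $x'$. Under $\nu_x$, therefore, the first step is an SRW step to $x'$, and the law of the remainder $\omega^-$ depends only on $x'$. The following unmarked blocks depend on this block only through $\omega^-$.

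It follows that $Y$ moves from the start of one marked block to the start of the next, or to time $n+1$, by a kernel $PQ$ with $Q$ stochastic and $H$-invariant. Moreover, the positions at these times form a Markov chain. So Lemma 2.7 applies.

The variable $s$ is binomial with mean $L$, so $\mathbb P(s<L/2)\le e^{-L/8}$. Hence
$$\mathbb P(Y_{n+1}=y)\le e^{-L/8}+C_1\exp\big(-c_1(L/2)^{\gamma/3}\big).$$

Now $L^{\gamma/3}=\exp(\frac43a\ell^\gamma)$, so (3.5) shows that $M_1$ and $J$ are $o(L^{\gamma/3})$. The right side of (3.7) is therefore at most $e^{-J}$. Adding $\mathbb P(\mathcal K^c)$ gives
$$p_{n+1}\le3e^{-2\psi(n)}\le e^{-\psi(n+1)}.$$
∎

### 3.5 The range grows linearly

**Proposition 3.6.** *Let $H$ be unimodular and the rule $\kappa$-elliptic. If (A) holds for all $t\ge1$ and (B) for all $t\ge n_1$, then (1.3) holds.*

*Proof.* The preceding results now hold for every large $n$. Put $\varphi(n,\alpha)=\mathbb P(|R_n|<\alpha n)$ and $m=\lceil\sqrt n\rceil$. We claim that for large $n$ and all $\alpha\in(0,1]$,
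$$\varphi(m,\alpha)\le m^{-2}\quad\Longrightarrow\quad\varphi(n,\alpha-n^{-1/5})\le n^{-2}. \tag{3.8}$$

Let $j=j(w)$ and $r=\lceil g(n)\rceil$. Call a time $s$ *free* if $X[s,s+r]$ has at most $j+1$ contacts with $X[0,s]$.

If $R_t$ is $w$-thin, Lemma 3.3 shows that one of the times $t+1,\dots,t+j+1$ is free with conditional probability at least $\kappa^{2j+2}/2$. This event is decided by time $t+j+1+r$. Put
$$h=(j+1+r)\big\lceil12\kappa^{-2j-2}\log n\big\rceil=n^{o(1)}.$$
By repeated trials, the probability that $R_n$ is $w$-thin and a given interval $[t,t+h]\subseteq[0,n]$ contains no free time is at most $n^{-6}$.

Divide $[0,n]$ into as many disjoint periods $[t,t+h+m]$ as possible. There are at most $\sqrt n$ of them. Call a period *poor* if, for some $s\in[t,t+h]$, the path $X[s,s+m]$ has at most $j+1$ contacts with $X[0,s]$ and fewer than $\alpha m$ distinct vertices.

By Lemma 2.5, given $\mathscr F_t$, a period is poor with probability at most
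$$(h+1)\kappa^{-j-1}\varphi(m,\alpha)\le n^{-1/2}.$$
Hence the probability of at least $i=\lceil n^{1/4}\rceil$ poor periods is at most $1/i!$.

With Propositions 3.2 and 3.4, we conclude that the following hold with probability at least $1-n^{-2}$:

- $\Lambda_n\le g(n)$;
- each period has a free time $s\in[t,t+h]$;
- at most $n^{1/4}$ periods are poor.

Since $\Lambda_n\le r$, for such an $s$ the whole path $X[s,s+m]$ has at most $j+1$ contacts with $X[0,s]$. So each period that is not poor adds at least $\alpha m-j-1$ vertices to the range. Thus
$$|R_n|\ge(\alpha m-j-1)\Big(\frac n{h+m+1}-1-n^{1/4}\Big)\ge(\alpha-n^{-1/5})n,$$
which proves (3.8).

Finally, fix a large $m_0$ and put $\alpha=1/(g(m_0^2)+1)=m_0^{-o(1)}$. If $\Lambda_m\le g(m)$, no vertex is visited more than $g(m)+1$ times by time $m$. So $\varphi(m,\alpha)\le m^{-3}$ for $m\in(m_0,m_0^2]$.

Every $n>m_0^2$ is brought into this interval by iterating $n\mapsto\lceil\sqrt n\rceil$. The losses in (3.8) along the way sum to at most $2m_0^{-2/5}\le\alpha/2$. Hence $\varphi(n,\alpha/2)\le n^{-2}$ for all $n>m_0^2$, and the Borel–Cantelli lemma gives (1.3). ∎

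### 3.6 Proofs of the main results

*Proof of Theorem 2.3.* Take $c$ satisfying (3.3). Take $n_0$ so large that Propositions 3.4 and 3.5 hold for all $n\ge n_0$. Given (A) for $t\le n$ and (B) for $n_1\le t<n$, they give (B) at time $n$ and (A) at time $n+1$, with the improved bounds in the statement. Induction and Proposition 3.6 finish the proof. ∎

*Proof of Theorem 2.2.* Suppose first that $H$ is unimodular. Let $\kappa=1/(2k)$, and choose $c<\gamma/3$ satisfying (3.3). By Lemma 2.7 with all $Q_i$ equal to the identity, SRW satisfies $p_t\le C_1\exp(-c_1t^{\gamma/3})$. So for some $K\ge1$ it satisfies $p_t\le\frac K2e^{-\psi(t)}$ for all $t$. It also satisfies
$$\mathbb P(\Lambda_t>g(t))\le(t+1)\sum_{s>g(t)}p_s\longrightarrow0.$$
Choose $n_1$ so that this probability is at most $1/8$ for $t\ge n_1$.

Let $n_0$ be given by Theorem 2.3, and take $\varepsilon\le1/2$ with $(1+\varepsilon)^{n_0}\le2$. An $\varepsilon$-weak rule is $\kappa$-elliptic. Under it, each event depending on the first $n_0$ steps is at most twice as likely as under SRW. So (A) and (B) hold, and Theorem 2.3 gives (1.2) and (1.3).

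If $H$ is not unimodular, then $G$ is non-amenable [20]. Hence $P^n(x,y)\le\varrho^n$ for some $\varrho<1$ [16, Chapter 6]. As in [5], a direct comparison with SRW suffices. Choose $\varepsilon$ with $\varrho'=(1+\varepsilon)\varrho<1$. Then $p_n\le\varrho'^{\,n}$, which implies (1.2).

There are at most $k^{2s}$ connected sets of size $s$ containing $o$, and $X_n$ lies in a given one with probability at most $s\varrho'^{\,n}$. Thus
$$\mathbb P(|R_n|\le\alpha n)\le n^2k^{2\alpha n}\varrho'^{\,n},$$
which is summable for small $\alpha$. This gives (1.3).

In both cases (1.2) is summable in $n$, so the walk is transient. ∎

*Proof of Corollary 2.4.* We have just seen that $1$ belongs to the set. Let $\delta$ belong to it. Choose $\kappa$ valid for all parameters near $\delta$, and then $c$ small. Choose $K$ and $n_1$ so that the $\delta$-ORRW satisfies (A) with $K/2$ for all $t$, and (B) with $1/8$ for all $t\ge n_1$. The law of the first $n_0$ steps is continuous in $\delta$, so Theorem 2.3 applies to all nearby parameters. ∎

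## 4 Some examples

**Example 4.1 (Groups).** A finitely generated group that is solvable, linear or elementary amenable is either virtually nilpotent or of exponential growth [17, 21, 3]. In the second case Theorem 1.1 applies to all its Cayley graphs. Amenable examples include the lamplighter groups $\mathbb Z_2\wr\mathbb Z^d$, the Baumslag–Solitar group $BS(1,2)$, and lattices in Sol.

The first Grigorchuk group has subexponential growth and satisfies (1.1) with $\gamma=1/2$ [11]. Whether slower superpolynomial growth exists is the subject of the gap conjecture [12].

**Example 4.2 (Other walks).** Theorem 2.2 covers the directed ORRW. It also covers edge-reinforced walks whose weights are any function of the number of crossings with values close enough to $1$.

Consider next a random walk on a Cayley graph in an i.i.d. environment whose transition probabilities lie in $[(1-\varepsilon)/k,(1+\varepsilon)/k]$. Its annealed law follows an $\varepsilon$-weak local rule. Under (1.1), and for small $\varepsilon$, the walk is therefore transient in almost every environment.

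**Example 4.3 (Invariance is needed).** Suppose that $G$ has subexponential growth, and give the edge $\{x,y\}$ conductance $\exp(-\varepsilon\min\{d(o,x),d(o,y)\})$. The total conductance is finite, so the associated Markov chain is positive recurrent. Yet its transition probabilities are within a factor $e^{\varepsilon}$ of those of SRW. On Grigorchuk's group, then, Theorem 1.1 cannot follow from closeness of the step probabilities alone.

**Example 4.4 (No exponential decay on amenable graphs).** Let $G$ be amenable, and let $\delta>0$ and $\theta<1$. Choose $r$ with $P^{2r}(o,o)\ge\theta^{2r}$. With positive probability the $\delta$-ORRW begins with a closed path that crosses every edge meeting $B(o,r)$. Afterwards it moves as SRW inside that ball, as in the finite setting of [13].

Repeating loops of length $2r$ gives $\limsup_n\mathbb P(X_n=o)^{1/n}\ge\theta$. So this limit superior equals $1$, and (1.2) cannot be improved to an exponential bound.

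## 5 Supplementary proofs

### 5.1 Proof of Lemma 2.5

Both probabilities are products of step probabilities. If $\eta_i\notin\pi$, then no step of $\pi$ starts or ends at $\eta_i$. The two local histories then agree, and so do the two factors. At a contact, both factors lie in $[\kappa,1]$. ∎

### 5.2 Proof of Lemma 2.6

At most $d+1$ elements $t$ of $D$ satisfy $D\cap(t+d,n]=\emptyset$. Hence, for every stopping time $\tau$, on $\{\tau\le n\}$,
$$\mathbb E\Big[\sum_{t\in D,\ t\ge\tau}q_t\ \Big|\ \mathscr F_\tau\Big]\le d+1.$$

Let $\tau_0=\min D$. For $l\ge1$, let $\tau_l$ be the first time $t$ at which $\sum_{s\in D,\,s\le t}q_s\ge3(d+1)l$. The terms strictly before $\tau_l$ sum to at most $3(d+1)l$. So $\tau_{l+1}<\infty$ forces the terms from $\tau_l$ onwards to sum to at least $3(d+1)$.

By Markov's inequality, this has conditional probability at most $1/3$ given $\mathscr F_{\tau_l}$. Thus $\mathbb P(\tau_i<\infty)\le3^{-i}\,\mathbb P(D\ne\emptyset)$. ∎

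### 5.3 Proof of Lemma 2.7

Let $f$ be a probability vector on $V$, and let $\|\cdot\|$ be the $\ell^2$ norm. Each $Q_i$ is doubly stochastic, so $\|fQ_i\|\le\|f\|$. Also
$$\|f\|^2-\|fP\|^2=\mathcal E(f):=\frac12\sum_{x,y}P^2(x,y)(f(x)-f(y))^2.$$

Fix $r\ge1$. Let $\Pi(x,\cdot)$ be uniform on the set of endpoints of paths of length $2r$ from $x$. The kernel $\Pi$ is symmetric. The set contains every vertex of $B(x,2r)$ at even distance from $x$, and every other vertex of that ball is adjacent to one of these. So the set has at least $e^{br^\gamma}/(k+1)$ elements, and
$$\|f\Pi\|^2\le\sup f\Pi\le(k+1)e^{-br^\gamma}.$$

Let $\zeta^x$ be a uniformly chosen path of length $2r$ from $x$ to an endpoint with law $\Pi(x,\cdot)$. By Jensen's inequality and Cauchy–Schwarz,
$$\|f-f\Pi\|^2\le r\sum_{i=0}^{r-1}\sum_x\mathbb E\big(f(\zeta^x_{2i})-f(\zeta^x_{2i+2})\big)^2.$$
By mass transport, $\sum_x\mathbb P(\zeta^x_{2i}=z)=1$. For each $i$, therefore, an ordered pair $(z,z')$ receives total weight at most $1$ in this sum. Each pair that occurs has $P^2(z,z')\ge k^{-2}$. Hence $\|f-f\Pi\|^2\le2k^2r^2\mathcal E(f)$.

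By the triangle inequality, either
$$\|f\|^2\le4(k+1)e^{-br^\gamma}\qquad\text{or}\qquad \mathcal E(f)\ge\frac{\|f\|^2}{8k^2r^2}.$$
The norm never increases along the sequence of kernels, and $\|\mu\|\le1$. So $f=\mu PQ_1\cdots PQ_s$ satisfies
$$\|f\|^2\le4(k+1)e^{-br^\gamma}+\exp\Big(-\frac s{8k^2r^2}\Big).$$
Take $r=\lceil s^{1/3}\rceil$ and use $\sup f\le\|f\|$. ∎
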